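\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\title{A Topological Characterisation of Fano Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

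\begin{document}

\maketitle
\pagestyle{plain}

\tableofcontents

\section{Introduction}

This paper classifies the Fano manifolds of dimension $n \ge 3$ which are homeomorphic to a smooth hypersurface in $\bP^{n+1}$. The answer depends on the factorisations of the degree $d$. If $d$ is prime, the only such manifolds are the hypersurfaces themselves. In general there is one family for each chain of divisors $a_1 \mid a_2 \mid \dots \mid a_k=d$. Its members are weighted complete intersections, which we call \emph{towers}, and they all deform to hypersurfaces. Thus a Fano manifold homeomorphic to a hypersurface is deformation equivalent to it. We prove the same for Calabi--Yau manifolds homeomorphic to a hypersurface of degree $n+2$. In particular we determine all smooth projective limits of Fano and Calabi--Yau hypersurfaces, in every degree and every dimension $n \ge 3$.

For projective space the problem was solved by Hirzebruch and Kodaira \cite{HK}, and for quadrics by Brieskorn \cite{Br}. Cubics and quartics fall within Fujita's theory of the $\Delta$-genus \cite{Fu}. Mori \cite{Mo} found that hypersurfaces of composite degree have smooth limits which are not hypersurfaces, and asked whether this can happen in prime degree when $n \ge 3$. Ottem and Schreieder \cite{OS} gave numerical characterisations of quintics in all these dimensions and of septic threefolds, and so answered Mori's question in those cases. See \cite{DS} and \cite{DLT} for recent accounts. Towers of arbitrary length are among the iterated univariate coverings of Catanese and Lee \cite{CL}, who studied limits for which the limiting map to projective space is a generically finite morphism.

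The main difficulty is to show that the ample generator $L$ of the Picard group has no base points. Let $W \subset \bP^{n+1}$ be the image of the rational map defined by $|L|$. The argument rests on three observations:
\begin{enumerate}
\item The cohomology ring and the Hilbert function prevent $W$ from containing a linear space of dimension greater than $n/2$.
\item A base point makes the projective degrees of the map decrease. Past the middle degree, a decrease by exactly $1$ produces a linear space forbidden by (1). So the total decrease is roughly $n$ or more, and $d$ is too small to allow this.
\item Once there are no base points, the Hilbert function alone forces the section ring of $L$ to be a succession of simple integral extensions.
\end{enumerate}
The use of the cohomology below the middle degree to control linear sections follows \cite{OS}.

The paper is arranged as follows. Section~\ref{setup} defines towers, states the results, and reduces them to a numerical statement. In Section~\ref{linear} we prove (1), and in Section~\ref{degree} we bound the degree of $W$ from below. Section~\ref{exceptional} proves (2), and Section~\ref{free} combines these estimates to exclude base points. We prove (3) in Section~\ref{classn}. Section~\ref{examples} gives examples and records what our method leaves open. In particular, we do not settle Mori's question for primes greater than $n+2$.

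\section{Definition of the towers} \label{setup}

\begin{notn}
The ground field is $\bC$. We fix integers $n \ge 3$ and $d \ge 2$, and write
$$h=\lfloor n/2 \rfloor, \qquad r=\lceil n/2 \rceil =n-h .$$
The Hilbert polynomial of a hypersurface of degree $d$ in $\bP^{n+1}$ is denoted
$$p(t)=\binom{t+n+1}{n+1}-\binom{t-d+n+1}{n+1}.$$
\end{notn}

\begin{defn}
Let $2 \le a_1<a_2<\dots<a_k=d$ be integers, each dividing the next. Give $x_0,\dots,x_{n+1}$ weight $1$ and $y_i$ weight $a_i$. A \emph{tower of degree $d$ and type $(a_1,\dots,a_k)$} is a smooth scheme
$$Y=(f_1=\dots=f_k=0) \subset \bP(1^{n+2},a_1,\dots,a_{k-1}),$$
where
\begin{enumerate}
\item $f_i$ is a nonzero form of degree $a_i$ in $x_0,\dots,x_{n+1},y_1,\dots,y_{i-1}$, and
\item $f_{i+1}$ contains the monomial $y_i^{a_{i+1}/a_i}$, for $1 \le i<k$.
\end{enumerate}
\end{defn}

\begin{rem}
By (2), the $x_j$ have no common zero on $Y$. So $\cO_Y(1)$ is an ample line bundle, and $\omega_Y=\cO_Y(d-n-2)$ by adjunction. A tower with $k=1$ is a hypersurface. Mori's examples have $k=2$.
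\end{rem}

\begin{thm} \label{thm-main}
Let $Y$ be a compact K\"ahler manifold of dimension $n \ge 3$.
\begin{enumerate}
\item Suppose that $Y$ is Fano. Then $Y$ is homeomorphic to a smooth hypersurface of degree $d$ if and only if $Y$ is a tower of degree $d$. In that case $d \le n+1$.
\item Suppose that $c_1(Y)=0$. Then $Y$ is homeomorphic to a smooth hypersurface of degree $n+2$ if and only if $Y$ is a tower of degree $n+2$.
\end{enumerate}
When these conditions hold, $Y$ deforms to a smooth hypersurface of the same degree. If the degree is prime, $Y$ is itself a hypersurface.
\end{thm}

\begin{thm} \label{thm-limits}
Assume $d \le 2r+2$, for example $d \le n+2$. Suppose that one fibre of a smooth projective morphism with connected base is a hypersurface of dimension $n$ and degree $d$. Then every fibre is a tower of degree $d$. Every such tower occurs in this way.
\end{thm}

Both theorems will be deduced, later in this section, from a statement which mentions neither homeomorphisms nor families.

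\begin{defn} \label{defn-num}
A \emph{numerical hypersurface of degree $d$} is a smooth projective variety $Y$ of dimension $n$, with an ample line bundle $L$, such that
\begin{enumerate}
\item for $i<n$, the group $H^i(Y,\bZ)$ is zero if $i$ is odd and is generated by $L^{i/2}$ if $i$ is even, and
\item $\chi(Y,tL)=p(t)$ for all $t$.
\end{enumerate}
\end{defn}

\begin{rem}
Since $n \ge 3$, condition (1) gives $\Pic Y=\bZ L$. The two leading coefficients of $p$ then give $L^n=d$ and $K_Y=(d-n-2)L$.
\end{rem}

\begin{thm} \label{thm-num}
A numerical hypersurface $(Y,L)$ of degree $d \le 2r+2$ is a tower of degree $d$, with $L=\cO_Y(1)$.
\end{thm}

This is the combination of Theorems~\ref{thm-free} and \ref{thm-tower} below.

\begin{lem}[compare \cite{Mo}, \cite{CL}] \label{lem-deform}
A tower of degree $d$ is a fibre of a smooth projective family over a disc whose other fibres are hypersurfaces of degree $d$.
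\end{lem}

\begin{proof}
Consider the subscheme of $\bP(1^{n+2},a_1,\dots,a_{k-1}) \times \bA^1_s$ given by
$$f_1=sy_1, \quad \dots, \quad f_{k-1}=sy_{k-1}, \quad f_k=0 .$$
Its fibre over $0$ is smooth of codimension $k$ and lies in the smooth locus of the ambient space. So it is smooth over a neighbourhood of $0$. For $s \neq 0$ we eliminate $y_1,\dots,y_{k-1}$ in turn. This leaves one equation of degree $d$ in the $x_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Lemma~\ref{lem-deform} gives the `if' statements and the claim about deformations. A tower of prime degree has $k=1$. It remains to prove the `only if' statements. We compute the Hilbert polynomial as in \cite{HK}.

Let $f \colon Y \to X$ be a homeomorphism onto a smooth hypersurface of degree $d$, with hyperplane class $H$. Then $H^2(Y,\bZ) \cong \bZ$, so $Y$ is projective and this group has an ample generator $L$. All smooth hypersurfaces of degree $d$ are diffeomorphic, so we may take $X$ to be the Fermat hypersurface. Composing with complex conjugation if necessary, we may assume $f^{*}H=L$. Then $f$ preserves orientation because $L^n>0$. Condition (1) of Definition~\ref{defn-num} holds by the Lefschetz hyperplane theorem.

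Write $c_1(Y)=\iota L$ and $\iota_0=n+2-d$. Since $f$ preserves $w_2$, the number $t_0=(\iota-\iota_0)/2$ is an integer. Rational Pontryagin classes are invariant under homeomorphisms \cite{No}, so Riemann--Roch gives
$$\chi(Y,tL)=\int_Y e^{(t+\iota/2)L}\hat{A}(Y)=p(t+t_0).$$

In case (2) we have $t_0=0$. In case (1) we have $\chi(\cO_Y)=1$, so by Serre duality on $X$,
$$1=p(t_0)=h^0(X,t_0H)+(-1)^n h^0(X,(t_0-\iota)H).$$
Here $\iota \ge 1$. If $t_0<0$ the right hand side is zero. If $t_0>0$ it is at least $h^0(X,t_0H)-h^0(X,(t_0-1)H)>1$. So again $t_0=0$, and $d=n+2-\iota \le n+1$. In both cases $(Y,L)$ is a numerical hypersurface of degree $d \le n+2 \le 2r+2$, and Theorem~\ref{thm-num} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-limits}]
Parallel transport preserves the integral cohomology ring, the Chern classes, and the class of a relatively ample line bundle. Hence every fibre is a numerical hypersurface of degree $d$. Now apply Theorem~\ref{thm-num} and Lemma~\ref{lem-deform}.
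\end{proof}

\section{Linear subspaces of the image} \label{linear}

\begin{notn}
From here to the end of Section~\ref{classn}, $(Y,L)$ is a numerical hypersurface of degree $d \le 2r+2$. Note that $d \le n+3$. Let $R=\bigoplus_{t \ge 0} H^0(Y,tL)$, a normal graded domain of dimension $n+1$.
\end{notn}

\begin{lem} \label{lem-CM}
$R$ is Cohen--Macaulay, with Hilbert series $(1-z^d)/(1-z)^{n+2}$.
\end{lem}

\begin{proof}
Let $0<i<n$. Kodaira vanishing gives $H^i(tL)=0$ for $t<0$ and for $t>d-n-2$. As $d \le n+3$, in the remaining cases $tL$ is $\cO_Y$ or $K_Y$. There the vanishing follows from Definition~\ref{defn-num}(1), Hodge theory and Serre duality. So $R$ is Cohen--Macaulay. Moreover
$$h^0(tL)=p(t)-(-1)^n h^0((d-n-2-t)L).$$
For $t \ge 1$ we have $d-n-2-t \le 0$, so the right hand side has the same value as for a hypersurface.
\end{proof}

\begin{notn}
Let $x_0,\dots,x_{n+1}$ be a basis of $R_1$, and let $P$ be the polynomial ring on this basis. Let $I$ be the kernel of $P \to R$. It is the ideal of the closure $W \subset \bP^{n+1}$ of the image of the map defined by $|L|$. Let $a \ge 2$ be the least degree in which $I$ is nonzero, and let $q=\dim I_2$. By Lemma~\ref{lem-CM} we have $a \le d$, and
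\begin{equation} \label{eq-low}
P_t \to R_t \mbox{ is an isomorphism for } t<a .
\end{equation}
\end{notn}

\begin{thm} \label{thm-linear}
The variety $W$ has the following properties.
\begin{enumerate}
\item Every linear subspace contained in $W$ has dimension at most $h$.
\item Every nonzero quadric in $I$ has rank at least $2r+1$, and $q \le 3$.
\item If $q \ge 2$, then $n=2h$ and $W$ lies on a smooth quadric. Moreover the linear subspaces of dimension $h$ in $W$ do not cover a dense subset of $W$.
\end{enumerate}
\end{thm}

\begin{lem} \label{lem-regular}
Any $j \le r$ linearly independent elements $l_1,\dots,l_j \in R_1$ form a regular sequence in $R$.
\end{lem}

\begin{proof}
We show by induction on $j$ that the sequence is regular, and that $R/(l_1,\dots,l_j)$ is a domain if $j<r$. The element $l_j$ is nonzero in the domain $R/(l_1,\dots,l_{j-1})$, so the sequence is regular. It cuts out a subscheme of $Y$ of pure codimension $j$ and $L$-degree $d$.

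If $j<r$ then $2j<n$. So the class of each irreducible component is a positive integer multiple of $L^j$, and has degree at least $d$. The subscheme is therefore irreducible and generically reduced. Being Cohen--Macaulay, $R/(l_1,\dots,l_j)$ is a domain.
\end{proof}

\begin{lem} \label{lem-koszul}
A nonzero form $Q \in I_a$ does not vanish on any linear subspace of $\bP^{n+1}$ of codimension at most $r$.
\end{lem}

\begin{proof}
Suppose $Q=\sum_{i=1}^j l_ig_i$ in $P$, where $j \le r$ and the $l_i$ are independent linear forms. Then $\sum l_ig_i=0$ in $R$. By Lemma~\ref{lem-regular} this is a Koszul relation. That is, $g_i=\sum_k c_{ik}l_k$ in $R_{a-1}$ for a skew-symmetric matrix $(c_{ik})$ with entries in $R_{a-2}$. By (\ref{eq-low}) these equations hold in $P$. Hence $Q=\sum c_{ik}l_il_k=0$ in $P$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-linear}]
(1) By Lemma~\ref{lem-koszul}, such a subspace has dimension at most $(n+1)-(r+1)=h$.

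(2) A quadric of rank at most $2r$ vanishes on a linear subspace of codimension $r$. So Lemma~\ref{lem-koszul} gives the bound on the rank. As $2r+1 \ge n+1$, every nonzero member of $I_2$ has corank at most $1$. The quadrics of corank at least $2$ have codimension $3$ in the projective space of all quadrics, so $q \le 3$.

(3) Choose a pencil in $I_2$. It has a singular member, so $2r+1 \le n+1$ and $n$ is even. If all members were singular, they would all have corank $1$. We would get an exact sequence of bundles on $\bP^1$,
$$0 \to \cK \to \cO^{n+2} \to \cO(1)^{n+2} \to \cK^{\vee}(1) \to 0,$$
with $\cK$ of rank $1$. Taking degrees gives $n+2=1-2\deg \cK$, which is impossible. So the pencil has a smooth member $Q_1$, and finitely many singular members, each with a single vertex.

Let $U \subset \bC^{2h+2}$ be a subspace of dimension $h+1$ whose projectivisation lies in $W$. Each member of the pencil induces a map $U \to (\bC^{2h+2}/U)^{\vee}$ between spaces of the same dimension. For some member this map has a kernel, and then $U$ contains the vertex $v$ of that member. Since $U$ is isotropic for $Q_1$, it lies in the hyperplane orthogonal to $v$ with respect to $Q_1$. There are finitely many such hyperplanes, and none contains $W$.
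\end{proof}

\section{Bounding the degree of the image} \label{degree}

\begin{notn}
Let $m$ be the dimension of $W$, let $w=n+1-m \ge 1$ be its codimension, and let $D$ be its degree. We have $m \ge 1$ since $W$ is irreducible and spans $\bP^{n+1}$. We will often use the identity
$$m-1-h=r-w .$$
\end{notn}

\begin{thm} \label{thm-degree}
Suppose $w \ge 2$. Then $D \ge 2w$. If $q \le 1$, then $D \ge 2w+2$.
\end{thm}

The next lemma is the usual count of quadrics by successive hyperplane sections, going back to Castelnuovo (compare \cite{Fu}).

\begin{lem} \label{lem-quadrics}
$D+q \ge \binom{w+2}{2}$.
\end{lem}

\begin{proof}
Let $W_m \to W$ be a resolution, and let $H$ be the pullback of the hyperplane class. There is a dominant rational map from $Y$ to $W_m$. Holomorphic $1$-forms on $W_m$ pull back injectively to $Y$, and sections of $H$ pull back injectively to sections of $L$. Hence $H^1(\cO_{W_m})=0$ and $h^0(W_m,H)=n+2$.

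Cut by general hyperplanes to obtain $W_m \supset W_{m-1} \supset \dots \supset W_0$. For $j \ge 1$ the variety $W_j$ is smooth and irreducible of dimension $j$, and $H$ is nef and big on it. The scheme $W_0$ consists of $D$ points. Kawamata--Viehweg vanishing and descending induction give $H^1(\cO_{W_j})=0$ for $j \ge 2$. Therefore $h^0(W_j,H)=w+1+j$ for $j \ge 1$. Summing the inequalities
$$h^0(W_j,2H) \le h^0(W_j,H)+h^0(W_{j-1},2H)$$
we find
$$\binom{n+3}{2}-q \le h^0(W_m,2H) \le \binom{n+3}{2}-\binom{w+2}{2}+D,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-degree}]
For $w \ge 3$ we have $\binom{w+2}{2} \ge 2w+4$, and the result follows from Lemma~\ref{lem-quadrics} and $q \le 3$.

Let $w=2$, so that $D \ge 6-q$. This suffices if $q=0$. Otherwise $W$ is a divisor on a quadric of rank at least $2r+1 \ge 5$. The coordinate ring of such a quadric is factorial (\cite{Har}, Exercise~II.6.5), so $D$ is even. Thus $D \ge 6$ if $q=1$, and $D \ge 4$ in all cases.
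\end{proof}

\section{The exceptional divisors} \label{exceptional}

Throughout this section we suppose that $|L|$ has a base point.

\begin{notn}
Let $\fb \subset \cO_Y$ be the base ideal, and let $\pi \colon \tilde{Y} \to Y$ be its normalised blowup. Write
$$\fb \cO_{\tilde{Y}}=\cO_{\tilde{Y}}(-E), \qquad E=\sum \nu_F F,$$
where the $F$ are distinct prime divisors. We write $L$ also for $\pi^{*}L$. The divisor $M=L-E$ defines a morphism $\psi \colon \tilde{Y} \to W$, and $(\pi,\psi) \colon \tilde{Y} \to Y \times W$ is finite. Put
$$\delta_i=M^i \cdot L^{n-i}, \qquad F_i=F \cdot M^i \cdot L^{n-1-i}, \qquad \tau_i=\delta_i-\delta_{i+1}=\sum_F \nu_F F_i .$$
These are nonnegative integers. We have $\delta_0=d$, and $\delta_i>0$ exactly when $i \le m$. Finally put
$$\alpha_F=n-1-\dim \pi(F), \qquad \beta_F=\dim \psi(F), \qquad b=\min_F \alpha_F .$$
The base locus has codimension $b+1$.
\end{notn}

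We use the Khovanskii--Teissier inequalities (\cite{La}, Theorem~1.6.1 and Variant~1.6.2) in the following form. Let $A$ and $B$ be nef divisors on an irreducible projective variety of dimension $e$, and let $s_i=A^i \cdot B^{e-i}$. Then
\begin{equation} \label{eq-KT}
s_j^{\,k-i} \ge s_i^{\,k-j}s_k^{\,j-i} \quad \mbox{ for } i \le j \le k .
\end{equation}

\begin{thm} \label{thm-drop}
One of the following holds.
\begin{enumerate}
\item $d \ge \delta_m+2(r-w)+1$.
\item $h<b=m<n$ and $d=\delta_m \ge 2^{m+1-h}$. If $q \ge 2$, then $d \ge 2^{m+2-h}$.
\end{enumerate}
\end{thm}

The proof needs three lemmas.

\begin{lem} \label{lem-F}
Let $F$ be a component of $E$, and write $\alpha=\alpha_F$, $\beta=\beta_F$.
\begin{enumerate}
\item $\alpha \le \beta$, and $F_i>0$ exactly when $\alpha \le i \le \beta$. Moreover $F_{\beta} \ge \deg \psi(F)$.
\item If $\psi(F)$ is not a linear space, then $F_i \ge 2$ for $\alpha<i \le \beta$.
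\item If $\nu_F=1$, then $\psi$ maps the general fibre of $F \to \pi(F)$ onto a linear space of dimension $\alpha$. In particular $\alpha \le h$.
\end{enumerate}
\end{lem}

\begin{proof}
The divisor $L$ is pulled back from an ample divisor on $\pi(F)$, so $F_i=0$ for $i<\alpha$. As $(\pi,\psi)$ is finite, $M$ is ample on the fibres of $\pi$, so $F_{\alpha}>0$. In the same way $F_i=0$ for $i>\beta$, and $F_{\beta}$ is a positive multiple of $\deg \psi(F)$. Now (1) and (2) follow from (\ref{eq-KT}) on $F$, applied to the indices $\alpha \le i \le \beta$.

For (3), let $(\cO,\fm)$ be the local ring of $Y$ at the generic point of $\pi(F)$, and let $K$ be its residue field. It is regular of dimension $\alpha+1$. Trivialise $L$, so that $x_j \in \fm$, and consider the linear map
$$K^{n+2} \to \fm/\fm^2, \qquad (\bar{c}_j) \mapsto \sum c_jx_j .$$
If $(\bar{c}_j)$ is in the kernel, then $\sum c_jx_j$ has order at least $2>\nu_F$ along $F$. So it vanishes on $F$ as a local section of $M$. Hence the generic fibre of $F \to \pi(F)$ maps into the linear subspace of $\bP^{n+1}_K$ cut out by the kernel. This subspace has dimension at most $\alpha$. The fibre has dimension $\alpha$ and maps finitely, so its image is the whole subspace. The last assertion follows from Theorem~\ref{thm-linear}(1).
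\end{proof}

\begin{lem} \label{lem-tau}
We have $\tau_i \ge 1$ for $b \le i<m$. If also $i>h$, then $\tau_i \ge 2$.
\end{lem}

\begin{proof}
Lemma~\ref{lem-F}(1) gives $\tau_b>0$. By (\ref{eq-KT}) on $\tilde{Y}$, the ratio $\delta_{i+1}/\delta_i$ is nonincreasing for $i<m$. This proves the first claim.

Suppose $i>h$ and $\tau_i=1$. Then there is a component $F$ with $\nu_F=F_i=1$. By parts (3) and (1) of Lemma~\ref{lem-F}, we have $\alpha_F \le h<i \le \beta_F$. By part (2), $\psi(F)$ is a linear space. Its dimension $\beta_F$ exceeds $h$, contrary to Theorem~\ref{thm-linear}(1).
\end{proof}

\begin{lem} \label{lem-mult}
If $b>h$, then $\tau_b \ge 2^{b+1-h}$. If also $q \ge 2$, then $\tau_b \ge 2^{b+2-h}$.
\end{lem}

\begin{proof}
Let $c=b+1 \ge h+2$. Choose $k$ with $kL$ very ample, and let $T \subset Y$ be the intersection of $n-c$ general members of $|kL|$. Then $T$ is smooth of dimension $c$. It meets the base locus in a finite set of at least $k^{n-c}$ points. Over these points $M$ is numerically equivalent to $-E$. The formula for Samuel multiplicity in terms of a blowup (\cite{Ful}, Section~4.3) therefore gives
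$$k^{n-c}\tau_b=E \cdot (-E)^{c-1} \cdot \pi^{-1}(T)=\sum_y e(\fb \cO_{T,y}).$$
So it is enough to prove the stated bounds for each $e(\fb \cO_{T,y})$.

Trivialise $L$ near $y$. The $x_j$ define an analytic germ $x \colon (T,y) \to (\bC^{n+2},0)$ with an isolated zero, whose image lies in the affine cone $\hat{W}$ over $W$. Let $\rho$ be the rank of its differential at $y$. In suitable local coordinates on $T$ and linear coordinates on $\bC^{n+2}$,
$$x(\xi,\eta)=(\xi,\phi(\xi,\eta)), \qquad \xi \in \bC^{\rho}, \quad \eta \in \bC^{c-\rho},$$
where the components of $\phi$ lie in $\fm_y^2$. Hence
\begin{equation} \label{eq-mult}
e(\fb \cO_{T,y}) \ge e\bigl((\xi)+\fm_y^2\bigr)=2^{c-\rho}.
\end{equation}

The cone $\hat{W}$ contains $(\xi,0)=\lim_{\epsilon \to 0} \epsilon^{-1}x(\epsilon \xi,0)$ for every $\xi$. So $\rho-1 \le h$ by Theorem~\ref{thm-linear}(1), and in particular $\rho<c$. Take any nonconstant arc $\eta(\epsilon)$ through $0$, and write $\phi(0,\eta(\epsilon))=\epsilon^jv+O(\epsilon^{j+1})$ with $v \neq 0$. Since $\phi(\xi,\eta)-\phi(0,\eta)$ has components in $(\xi)\fm_y$, we have
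$$\lim_{\epsilon \to 0} \epsilon^{-j}x(\epsilon^j\xi,\eta(\epsilon))=(\xi,v).$$
Thus $\hat{W}$ contains $\bC^{\rho} \oplus \bC v$, and $\rho \le h$. With (\ref{eq-mult}) this gives the first bound.

Now suppose that $q \ge 2$ and $\rho=h$. As the arc varies, the directions $[v]$ fill the exceptional fibre of the blowup of the ideal generated by the components of $\phi(0,\eta)$. This fibre has dimension $c-\rho-1 \ge 1$. So $W$ contains infinitely many linear spaces of dimension $h$ through a fixed one of dimension $h-1$. By Theorem~\ref{thm-linear}(3), $W$ lies on a smooth quadric of dimension $2h$, and such a quadric contains only two. This contradiction shows that $\rho \le h-1$ when $q \ge 2$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-drop}]
We have $d-\delta_m=\sum_{i<m}\tau_i$. Statement (1) says that this sum is at least $2(m-1-h)+1$. That is trivial if $m \le h$, so assume $m>h$.

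If $b \le h$, then Lemma~\ref{lem-tau} gives $\tau_h \ge 1$ and $\tau_i \ge 2$ for $h<i<m$, and (1) follows. If $h<b<m$, then Lemmas~\ref{lem-tau} and \ref{lem-mult} show that the sum is at least
$$2^{b+1-h}+2(m-1-b) \ge 2(m-h),$$
and again (1) holds.

We always have $b \le m$ by Lemma~\ref{lem-F}(1), so the remaining case is $h<b=m$. Then $m \le n-1$, and $\delta_{m+1}=0$. Also $\tau_i=0$ for $i<m$. So $d=\delta_m=\tau_b$, and (2) follows from Lemma~\ref{lem-mult}.
\end{proof}

\section{Ruling out base points} \label{free}

\begin{thm} \label{thm-free}
Let $(Y,L)$ be a numerical hypersurface of degree $d \le 2r+2$. Then $|L|$ is base point free.
\end{thm}

\begin{proof}
Suppose that there is a base point. We use the notation of Section~\ref{exceptional} and show that $d \ge 2r+3$.

\emph{Case 1: $w=1$.} Here $m=n$, so Theorem~\ref{thm-drop} gives $d \ge 2r-1+\delta_n$. It suffices to show that $\delta_n \ge 4$. We have $\delta_n=D \cdot \deg \psi$ and $D \ge 2$. So if $\delta_n \le 3$, then $\psi$ is birational, $D$ is $2$ or $3$, and $d \ge 2r+1 \ge n+1$.

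On a resolution of $\tilde{Y}$, let $C$ be the intersection of $n-1$ general members of $|M|$. It is a smooth curve, birational to a plane curve of degree $D$. Since $Y$ is smooth, the relative canonical divisor over $Y$ is effective, and it does not contain $C$. Adjunction gives
$$D(D-3) \ge 2g(C)-2 \ge (d-n-2)\delta_{n-1}+(n-1)D .$$
Using $\delta_{n-1} \le d$ and $d \ge n+1$, we obtain
$$D(n+2-D) \le (n+2-d)\delta_{n-1} \le n+1 .$$
This is false for $D=2$ and for $D=3$, because $n \ge 3$.

In the remaining cases $w \ge 2$. Then $\tau_m=\delta_m>0$, so some component $F$ of $E$ has $\psi(F)=W$. By Lemma~\ref{lem-F}(1) we have $F_m \ge D$.

\emph{Case 2: $w \ge 2$ and $\nu_F=1$.} By Lemma~\ref{lem-F}(3), linear spaces of dimension $\alpha=\alpha_F$ cover a dense subset of $W$. As $W$ is not linear, $\alpha<m$. Parts (1) and (2) of the same lemma give
$$d \ge \sum_{i=\alpha}^m F_i \ge 1+2(m-1-\alpha)+D .$$
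If $q \le 1$, then $\alpha \le h$ and $D \ge 2w+2$, by Theorems~\ref{thm-linear} and \ref{thm-degree}. If $q \ge 2$, the same theorems give $\alpha \le h-1$ and $D \ge 2w$. Either way,
$$d \ge 1+2(r-w)+2w+2=2r+3 .$$

\emph{Case 3: $w \ge 2$ and $\nu_F \ge 2$.} Now $\delta_m \ge 2D \ge 4w$. If (1) of Theorem~\ref{thm-drop} holds, then $d \ge 2r+2w+1$ and we are done. So suppose that (2) holds, and put $u=m+1-h=r+2-w \ge 2$. We know that $d \ge 2^u$ and $d \ge 2D$, and we must show that $d \ge 2u+2w-1$.

If $u \ge 4$, averaging the two bounds gives $d \ge 2^{u-1}+D \ge 2u+2w$. If $u=2$, then $d \ge 4w \ge 2w+4$. Let $u=3$, so that we need $d \ge 2w+5$. By Theorem~\ref{thm-degree} this follows from $d \ge 2D$ unless $w=2$ and $q \ge 2$. In that case Theorem~\ref{thm-drop}(2) gives $d \ge 16$, which is enough.
\end{proof}

\section{Classification in the base point free case} \label{classn}

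\begin{thm} \label{thm-tower}
Let $(Y,L)$ be a numerical hypersurface of degree $d \le 2r+2$, and suppose that $|L|$ is base point free. Then $Y$ is a tower of degree $d$, with $L=\cO_Y(1)$.
\end{thm}

Under this hypothesis $R$ is finite over $P$. We construct $R$ from $P/I$ by adjoining one generator at a time. The point is that each intermediate ring is normal.

\begin{lem} \label{lem-normal}
Let $A \subset R$ be a graded subalgebra containing $R_1$. Suppose that $A$ is Gorenstein with canonical module $A(e-n-2)$, and that $A_t=R_t$ for all $t<e$. Then $A$ is normal.
\end{lem}

\begin{proof}
Suppose not. As $A$ is Cohen--Macaulay, there is a homogeneous prime $\fp$ of height $1$ such that $A_{\fp}$ is not a discrete valuation ring. Then $\fp A_{\fp}$ is not invertible, so $\Hom_A(\fp,A)=\Hom_A(\fp,\fp)$. This ring is contained in the normalisation of $A$, and hence in $R$. On the other hand,
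$$\Hom_A(\fp,A)/A \cong \Ext^1_A(A/\fp,A) \cong \omega_{A/\fp}(n+2-e).$$

The domain $A/\fp$ has dimension $n$ and is finite over $P$. So it is finite over a polynomial subring $B$ generated by $n$ elements of degree $1$. The trace is a nonzero element of degree $n$ in $\omega_{A/\fp}=\Hom_B(A/\fp,B(-n))$. It follows that $R/A$ is nonzero in degree $n-(n+2-e)=e-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tower}]
We construct graded subalgebras
$$A^{(j)}=P[y_1,\dots,y_{j-1}]/(f_1,\dots,f_j) \subset R,$$
where the $f_i$ and their degrees $a_i$ are as in the definition of a tower, except that $a_j$ need not equal $d$. Since $R$ is finite over $P$, the prime $I$ has height $1$. So $I=(f_1)$, with $\deg f_1=a_1 \ge 2$, and we set $A^{(1)}=P/I$.

Suppose that $A^{(j)}$ has been constructed. It is a complete intersection, with canonical module $A^{(j)}(a_j-n-2)$ and Hilbert series
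$$\frac{\prod_{i \le j}(1-z^{a_i})}{(1-z)^{n+2}\prod_{i<j}(1-z^{a_i})}=\frac{1-z^{a_j}}{(1-z)^{n+2}} .$$
Comparison with Lemma~\ref{lem-CM} shows that $a_j \le d$, and that $A^{(j)}$ agrees with $R$ in degrees less than $a_j$. If $a_j=d$, then $A^{(j)}=R$, and $Y=\Proj R$ is a tower.

If $a_j<d$, we can choose $y_j \in R_{a_j}$ outside $A^{(j)}$. It is integral over $A^{(j)}$, which is normal by Lemma~\ref{lem-normal}. So its monic minimal polynomial over the fraction field has coefficients in $A^{(j)}$, and has degree $s \ge 2$. This polynomial is weighted homogeneous of degree $a_{j+1}=sa_j$. By division with remainder, it generates the ideal of relations of $y_j$ over $A^{(j)}$. Lift it to a form $f_{j+1}$ and put $A^{(j+1)}=A^{(j)}[y_j]$. The degrees $a_j$ increase and are bounded by $d$, so the process terminates.
\end{proof}

\section{Examples} \label{examples}

\begin{ex}
Every type occurs: general forms $f_1,\dots,f_k$ define a smooth variety, by Bertini's theorem applied at each stage. The type is determined by $Y$. Indeed, $L$ is the ample generator of $\Pic Y$, and $a_1,\dots,a_{k-1}$ are the degrees greater than $1$ of the minimal generators of $R$. So for $d \le n+1$, the Fano manifolds homeomorphic to a hypersurface of degree $d$ form one family for each ordered factorisation of $d$ into factors greater than $1$.

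For $d=4$ we get the quartics and the double covers of quadrics. For $d=12$ and $n \ge 11$ there are eight families, of types
$$(12), \ (2,12), \ (3,12), \ (4,12), \ (6,12), \ (2,4,12), \ (2,6,12), \ (3,6,12).$$
For $n=10$ the same list gives the Calabi--Yau manifolds homeomorphic to a hypersurface of degree $12$.
\end{ex}

\begin{ex}
Horikawa \cite{Ho} constructed smooth limits of quintic surfaces on which $|L|$ has one simple base point and defines a map of degree $2$ onto a quadric. Here $n=2$ and $(\delta_0,\delta_1,\delta_2)=(5,5,4)$. These surfaces lie outside our hypotheses. Their invariants satisfy $\tau_h=1$, $\delta_n=4$ and $d=2r+3$, which is the case of equality in Case~1 of the proof of Theorem~\ref{thm-free}.
\end{ex}

\begin{rem}
Two problems are not addressed here. The first is Mori's question for primes $d>n+2$. When $d>2r+2$ the estimates of Section~\ref{free} give no contradiction, and when $d>n+3$ the proof of Lemma~\ref{lem-CM} also fails. The second is whether the assumption on $c_1(Y)$ in Theorem~\ref{thm-main} can be dropped. For instance, we do not exclude a manifold with ample canonical class which is homeomorphic to a Fano hypersurface.
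\end{rem}

\begin{thebibliography}{DLT}

\bibitem[Br]{Br} E.~Brieskorn, \emph{Ein Satz \"uber die komplexen Quadriken}, Math. Ann. \textbf{155} (1964), 184--193.

\bibitem[CL]{CL} F.~Catanese and Y.~Lee, \emph{Deformation of a generically finite map to a hypersurface embedding}, J. Math. Pures Appl. \textbf{125} (2019); arXiv:1708.07745.

\bibitem[DLT]{DLT} K.~DeVleming, J.~Li and S.~Torres, \emph{Weighted projective degenerations of $\bP^n$}, arXiv:2606.21660.

\bibitem[DS]{DS} K.~DeVleming and D.~Stapleton, \emph{Smooth limits of plane curves of prime degree and Markov numbers}, arXiv:2208.10595.

\bibitem[Fu]{Fu} T.~Fujita, \emph{Classification theories of polarized varieties}, London Math. Soc. Lecture Note Ser. 155, Cambridge University Press, 1990.

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Har]{Har} R.~Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

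\bibitem[HK]{HK} F.~Hirzebruch and K.~Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. \textbf{36} (1957), 201--216.

\bibitem[Ho]{Ho} E.~Horikawa, \emph{On deformations of quintic surfaces}, Invent. Math. \textbf{31} (1975), 43--85.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Mo]{Mo} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem[No]{No} S.~P.~Novikov, \emph{Topological invariance of rational classes of Pontrjagin}, Dokl. Akad. Nauk SSSR \textbf{163} (1965), 298--300.

\bibitem[OS]{OS} J.~C.~Ottem and S.~Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020), 140--158.

\end{thebibliography}

\end{document}
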